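\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,tikz}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\actson}{\curvearrowright}

\begin{document}

\begin{center}
{\LARGE\bf Torsion free inner amenable groups\vspace{0.5ex}\\ have property Gamma}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
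Effros asked in 1975 whether the von Neumann algebra of an inner amenable group has property Gamma, and Vaes showed that it need not. We prove that the answer is positive for all torsion free groups. More generally, every counterexample contains an infinite strictly increasing chain of finite centralizers. So inner amenability is equivalent to property Gamma for all groups without infinite locally finite subgroups and for all linear groups. Within these classes, inner amenability is an invariant of the group von Neumann algebra, and stable groups and McDuff groups have property Gamma. The method also shows that strong ergodicity and spectral gap coincide for affine actions on compact connected abelian groups of any dimension.
\end{abstract}

\section{Introduction}

Property Gamma is the invariant with which Murray and von Neumann \cite{MvN43} first told two II$_1$ factors apart. A tracial von Neumann algebra $(M,\tau)$ with separable predual has \emph{property Gamma} if it contains unitaries $w_n$ that tend to $0$ weakly and satisfy $\|x w_n - w_n x\|_2 \to 0$ for each $x \in M$. Following \cite{DV16}, we attribute this property to a countable group $G$ when $L(G)$ has it.

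Effros \cite{Ef73} set out to recognize property Gamma from the group alone. If $w_n \in L(G)$ are as above, the squared moduli of their Fourier coefficients are probability measures on $G$. Every limit point of these measures is a conjugation invariant mean that vanishes on finite sets. Groups carrying such a mean are called \emph{inner amenable}. Effros asked whether, conversely, an inner amenable group with infinite conjugacy classes (icc) has property Gamma. This was confirmed for particular groups, such as Thompson's group $F$ in \cite{Jo98} and, by Ozawa, the HNN extensions of \cite{Ki12a}. It was disproved in general by Vaes \cite{Va09}, and Li \cite{Li26} recently found a finitely generated counterexample. Both counterexamples are built around an infinite direct sum of finite groups.

We prove that torsion of this kind cannot be avoided. \emph{A torsion free group has property Gamma if and only if it is inner amenable} (Theorem \ref{thm.torsion-free}). More generally, \emph{an inner amenable group without property Gamma contains an infinite strictly increasing chain of finite centralizers} (Theorem \ref{thm.main}). Effros' question thus has a positive answer for every group without infinite locally finite subgroups, and for every linear group. No icc, finiteness or approximation hypothesis is needed.

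A group is called \emph{stable}, resp.\ \emph{McDuff}, if it has a free ergodic probability measure preserving (pmp) action whose orbit equivalence relation is stable, resp.\ whose crossed product is a McDuff factor. Deprez and Vaes \cite{DV16} determined all implications between these two properties, inner amenability and property Gamma. In general, stability and property Gamma are incomparable, by \cite{Ki12a,Ki12b}. For torsion free groups, the picture becomes the chain in Figure \ref{fig.summary}.

\begin{figure}[h]
\centering
\begin{tikzpicture}[>=stealth,thick,box/.style={draw,rounded corners,inner sep=5pt}]
\node[box] (S) at (0,0) {stable};
\node[box] (M) at (3,0) {McDuff};
\node[box] (I) at (7,0) {inner amenable};
\node[box] (G) at (12,0) {property Gamma};
\draw[->] (S) -- (M);
\draw[->] (M) -- node[above]{\small\cite{DV16}} (I);
\draw[->,dashed] (I.5) -- node[above]{\small Thm \ref{thm.torsion-free}} (G.175);
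\draw[->] (G.185) -- node[below]{\small\cite{Ef73}} (I.355);
\end{tikzpicture}
\caption{Implications for a countable torsion free group. The dashed one is new.}
\label{fig.summary}
\end{figure}

The idea is easiest to see when $G$ is torsion free. An almost conjugation invariant probability measure with finite support gives an almost central unit vector in $\ell^2(G)$. The difficulty, exploited in \cite{Va09}, is that this vector may be concentrated under a projection of very small trace. We push the measure forward by the maps $g \mapsto g^{n!}$. This does not harm almost invariance and does not increase the size of the support. As $n \to \infty$, the resulting elements $x_n \in L(G)$ stay bounded and $x_n^* x_n \to 1$ weakly, which rules out concentration. A central limit argument then produces almost central unitaries. In the presence of torsion, we replace $g$ by a finite tuple and its powers by generic elements of the bicentralizer of that tuple.

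The closest earlier result is due to Bannon, Marrakchi and Ozawa. By \cite[Theorem A]{BMO19}, an icc group has property Gamma as soon as it has a co-amenable subgroup with infinite centralizer. An invariant mean need not live on one conjugacy class, and Section \ref{sec.torsion-free} gives a version of this statement for families of subgroups, with a different and elementary proof. The study of centralizers of elements sampled from an invariant mean, and the construction of new means by integration, go back to Tucker-Drob \cite{TD14}. For icc linear groups, our conclusion can also be reached by combining \cite{BMO19} with the structure theorem in \cite{TD14}.

We will use the following terminology. A subset of a group $H$ is a \emph{Bohr neighborhood} if it contains $\rho^{-1}(O)$, where $\rho$ is a homomorphism from $H$ to a compact group and $O$ is a neighborhood of the identity. Finite index subgroups are Bohr neighborhoods. So are finite intersections of Bohr neighborhoods and their preimages under homomorphisms. A theorem of B.H.\ Neumann \cite{Ne54} says that no group is a finite union of left cosets of infinite index subgroups. It has the following standard consequence.

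\begin{lemma}\label{lem.neumann}
A Bohr neighborhood $V \subset H$ is not contained in a finite union of left or right cosets of infinite index subgroups of $H$.
\end{lemma}
\begin{proof}
Take $\rho^{-1}(O) \subset V$ with $O$ open. The translates $\rho(h)O$, $h \in H$, cover the compact closure of $\rho(H)$. Hence finitely many left translates of $V$ cover $H$. Since a right coset $Ek$ is a left coset of $k^{-1}Ek$, Neumann's theorem applies.
\end{proof}

\section{From bounded sequences to almost invariant unitaries}\label{sec.analytic}

Let $(M,\tau)$ be a tracial von Neumann algebra with separable predual. Closed balls of $M$ are then compact and metrizable in the weak topology.

\begin{definition}
Let $\Sigma$ be a finite set of trace preserving automorphisms of $M$ and let $\eps > 0$. A \emph{$(\Sigma,\eps)$-sequence} is a sequence $x_n \in M$ with $\sup_n \|x_n\| < \infty$ such that
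$$x_n \to 0 \; , \quad x_n^* x_n \to 1 \; , \quad x_n x_n^* \to 1 \quad\text{weakly,}$$
and $\|\al(x_n) - x_n\|_2 \leq \eps$ for all $n$ and all $\al \in \Sigma$.
\end{definition}

The bound on $\|x_n\|$ is allowed to depend on $\Sigma$ and $\eps$ in an arbitrary way. For inner automorphisms of a II$_1$ factor, the next proposition can be derived from Connes' spectral gap theorem \cite[Theorem 2.1]{Co75}. We also need outer automorphisms and algebras with a center, so we argue directly. Related central limit arguments appear in \cite{KT08} and \cite{BD26}.

\begin{proposition}\label{prop.unitaries}
Let $\cS$ be a countable set of trace preserving automorphisms of $M$. Assume that a $(\Sigma,\eps)$-sequence exists for every finite $\Sigma \subset \cS$ and every $\eps > 0$. Then there are unitaries $w_n \in M$ such that $w_n \to 0$ weakly and $\|\al(w_n) - w_n\|_2 \to 0$ for all $\al \in \cS$.
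\end{proposition}
\begin{proof}
\emph{Step 1: self-adjoint sequences.} Fix a finite $\Sigma \subset \cS$, a number $0 < \eps \leq 1$ and a $(\Sigma,\eps)$-sequence $x_n$. Write $x_n = a_n + i b_n$ with $a_n, b_n$ self-adjoint. Then $a_n \to 0$, $b_n \to 0$ and $a_n^2 + b_n^2 \to 1$ weakly. After passing to a subsequence, $a_n^2$ has a weak limit $z$, and then $b_n^2 \to 1-z$. For fixed $n$, we have $a_n b_k + b_k a_n \to 0$ weakly as $k \to \infty$. So if $k(n)$ grows fast enough, the self-adjoint elements $c_n = a_n + b_{k(n)}$ satisfy
$$c_n \to 0 \quad\text{and}\quad c_n^2 \to 1 \quad\text{weakly,} \qquad \|\al(c_n) - c_n\|_2 \leq 2\eps \quad\text{for all } \al \in \Sigma \; .$$
Put $R = \sup_n \|c_n\| < \infty$.

\emph{Step 2: a fourth moment bound that does not involve $R$.} Let $\cY \subset M$ be a finite set containing $1$. We claim that there is a self-adjoint $s \in M$ such that, for all $y \in \cY$ and $\al \in \Sigma$,
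\begin{equation}\label{eq.s}
|\tau(sy)| < \eps \; , \quad |\tau(s^2 y) - \tau(y)| < \eps \; , \quad \|\al(s) - s\|_2 \leq 3 \eps \; , \quad \tau(s^4) \leq 4 \; .
\end{equation}
For a fixed self-adjoint $S \in M$, Step 1 gives
\begin{align*}
& \lim_n \tau((S+c_n) y) = \tau(Sy) \; , \qquad \lim_n \tau((S+c_n)^2 y) = \tau(S^2 y) + \tau(y) \; ,\\
& \limsup_n \|\al(S+c_n) - (S+c_n)\|_2^2 \leq \|\al(S) - S\|_2^2 + 4 \eps^2 \; ,
\end{align*}
where the last line uses that $\al(c_n) - c_n \to 0$ weakly. Moreover,
$$\tau((S+c_n)^4) = \tau(S^4) + 4 \tau(S^3 c_n) + 4 \tau(S^2 c_n^2) + 2 \tau(S c_n S c_n) + 4 \tau(S c_n^3) + \tau(c_n^4) \; .$$
By the Cauchy--Schwarz inequality, $|\tau(S c_n S c_n)| \leq \tau(S^2 c_n^2)$ and $|\tau(S c_n^3)| \leq R^3 \|S\|_2$. Therefore,
$$\limsup_n \tau((S+c_n)^4) \leq \tau(S^4) + 6 \tau(S^2) + 4 R^3 \|S\|_2 + R^4 \; .$$
Put $S_0 = 0$ and $S_{j+1} = S_j + c_{n_j}$. Choosing at each stage $n_j$ large enough, we can arrange that for all $j \geq 0$, $y \in \cY$ and $\al \in \Sigma$,
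$$|\tau(S_j y)| < \eps \; , \quad |\tau(S_j^2 y) - j \tau(y)| < \eps \; , \quad \|\al(S_j) - S_j\|_2^2 \leq 5 j \eps^2 \; .$$
In particular $\tau(S_j^2) < j+1$, so that we can arrange at the same time that
$$\tau(S_{j+1}^4) \leq \tau(S_j^4) + 6(j+1) + 4 R^3 \sqrt{j+1} + R^4 \; .$$
Summing over $j$, we find $\tau(S_m^4) \leq 3m(m+1) + 4R^3 m^{3/2} + R^4 m$. For large $m$, this is at most $4m^2$, and then $s = m^{-1/2} S_m$ satisfies \eqref{eq.s}.

Now let $\Sigma$ increase to $\cS$, let $\cY$ increase to a $\|\cdot\|_2$-dense subset of $M$ and let $\eps \to 0$. We obtain self-adjoint elements $s_n \in M$ such that
\begin{equation}\label{eq.sn}
\tau(s_n y) \to 0 \; , \quad \tau(s_n^2 y) \to \tau(y) \; , \quad \|\al(s_n) - s_n\|_2 \to 0 \; , \quad \tau(s_n^4) \leq 4
\end{equation}
for all $\al \in \cS$. The first two limits hold for all $y \in M$, because $s_n$ and $s_n^2$ are bounded in $\|\cdot\|_2$.

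\emph{Step 3: unitaries.} Let $\cW$ be the set of weak limits of sequences of unitaries $v_n \in M$ that satisfy $\|\al(v_n) - v_n\|_2 \to 0$ for all $\al \in \cS$. We must show that $0 \in \cW$. The set $\cW$ is self-adjoint, and it is weakly closed by a diagonal argument. It is also closed under products: if $v_n \to v$ and $v'_n \to v'$ weakly, then $v_n v'_{k(n)} \to v v'$ weakly when $k(n)$ grows fast enough.

Fix $0 < t < 1$ and put $v_n = \exp(i t s_n)$. For self-adjoint $a,b \in M$, the formula $e^{ia} - e^{ib} = i \int_0^1 e^{ira} (a-b) e^{i(1-r)b} \, dr$ shows that $\|e^{ia} - e^{ib}\|_2 \leq \|a-b\|_2$. Hence a subsequence of $v_n$ converges weakly to an element $w \in \cW$. By Taylor's formula and $\tau(|s_n|^3) \leq 4^{3/4} < 3$, we have
$$\bigl\| v_n - 1 - i t s_n + \tfrac{1}{2} t^2 s_n^2 \bigr\|_1 \leq \tfrac{1}{2} t^3 \; .$$
In combination with \eqref{eq.sn}, this gives
\begin{equation}\label{eq.w}
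\bigl| \tau(wy) - (1 - \tfrac{1}{2} t^2) \tau(y) \bigr| \leq \tfrac{1}{2} t^3 \, \|y\| \quad\text{for all } y \in M \; .
\end{equation}
Let $p$ be the spectral projection of $w^* w$ for the set $\{1\}$. Since $(w^* w)^k \to p$ strongly, $p \in \cW$. Apply \eqref{eq.w} to $y = p w^*$. We have $\tau(wy) = \tau(p)$ and $|\tau(y)| \leq \tau(p)$, so that $\tau(p) \leq t$. Thus $\cW$ contains projections of arbitrarily small trace, and $0 \in \cW$.
\end{proof}

\section{All torsion free inner amenable groups have property Gamma}\label{sec.torsion-free}

Let $\Gamma$ be a countable group acting by automorphisms on a countable group $G$. The main example is $\Gamma = G$ acting by conjugation. We write $(u_g)_{g \in G}$ for the canonical unitaries of $L(G)$, and we identify $\gamma \in \Gamma$ with the automorphism $\al_\gamma$ of $L(G)$ given by $\al_\gamma(u_g) = u_{\gamma \cdot g}$.

The Bohr neighborhood in the following statement only serves for Corollary \ref{cor.consequences} and Theorem \ref{thm.affine}. Everywhere else, one can take $U = G$.

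\begin{proposition}\label{prop.sequences}
Assume that $\Gamma$ acts on a countable set $I$ with an invariant mean, and that for every $i \in I$, infinitely many elements of $G$ are fixed by $\Stab(i)$. Let $\Sigma \subset \Gamma$ be finite, $\eps > 0$ and $U \subset G$ a Bohr neighborhood. Then $L(G)$ contains a $(\Sigma,\eps)$-sequence $x_n$ with $\|x_n\|_2 = 1$ and $x_n \in \operatorname{span}\{u_g \mid g \in U\}$ for all $n$.
\end{proposition}
\begin{proof}
By Day's convexity argument, there is a finitely supported probability measure $\nu$ on $I$ with $\sum_{\si \in \Sigma} \|\si \cdot \nu - \nu\|_1 < \eps^2 \, \|\nu\|_1$. Both sides are additive over the $\Gamma$-orbits. After restricting and normalizing, we may thus assume that the support $\Omega$ of $\nu$ lies in a single orbit $\Gamma \cdot i_0$. Let $H < G$ be the infinite subgroup of all elements fixed by $\Stab(i_0)$. For $i = \gamma \cdot i_0$, the formula $\theta_i(h) = \gamma \cdot h$ gives a well defined injective homomorphism $\theta_i : H \to G$.

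For $h \in H$, let $\nu_h$ be the image of $\nu$ under the map $i \mapsto \theta_i(h)$ and put
$$x_h = \sum_{g \in G} \nu_h(g)^{1/2} \, u_g \; .$$
Then $\|x_h\|_2 = 1$ and $\|x_h\| \leq |\Omega|^{1/2}$. The map $i \mapsto \theta_i(h)$ is $\Gamma$-equivariant. So for all $\si \in \Sigma$,
$$\|\al_\si(x_h) - x_h\|_2^2 \leq \|\si \cdot \nu_h - \nu_h\|_1 \leq \|\si \cdot \nu - \nu\|_1 \leq \eps^2 \; .$$
These estimates hold for every $h \in H$. It remains to choose $h$ in such a way that the required weak limits hold.

For $i,j \in \Omega$, consider the subgroup $E_{ij} = \{h \in H \mid \theta_i(h) = \theta_j(h)\}$. Let $V$ be the set of all $h \in H$ that belong to every $E_{ij}$ of finite index in $H$ and that satisfy $\theta_i(h) \in U$ for every $i \in \Omega$. Then $V$ is a Bohr neighborhood in $H$. For $i,j \in \Omega$ and $g \in G$, define
\begin{align*}
A_i(g) &= \{h \in H \mid \theta_i(h) = g\} \; ,\\
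B_{ij}(g) &= \{h \in H \mid \theta_i(h) \theta_j(h)^{-1} = g\} \; ,\\
C_{ij}(g) &= \{h \in H \mid \theta_i(h)^{-1} \theta_j(h) = g\} \; .
\end{align*}
The set $A_i(g)$ is empty or a coset of the trivial subgroup, which has infinite index in $H$. If $h,k \in B_{ij}(g)$, then $k^{-1} h \in E_{ij}$. If $h,k \in C_{ij}(g)$, then $h k^{-1} \in E_{ij}$. So each of $B_{ij}(g)$ and $C_{ij}(g)$ is contained in a coset of $E_{ij}$. When $g \neq e$, both sets are disjoint from $E_{ij}$. In that case, they are either disjoint from $V$ or contained in a coset of an infinite index subgroup.

Let $F_n$ be finite sets increasing to $G$. By Lemma \ref{lem.neumann}, we can pick $h_n \in V$ outside all $A_i(g)$ with $g \in F_n$, and outside all $B_{ij}(g)$ and $C_{ij}(g)$ with $g \in F_n \setminus \{e\}$. Put $x_n = x_{h_n}$. The Fourier coefficients of $x_n$, of $x_n x_n^* - 1$ and of $x_n^* x_n - 1$ then vanish on $F_n$. For the last two, the coefficient at $e$ vanishes because $\|x_n\|_2 = 1$. These three sequences are bounded in norm, so that they converge to $0$ weakly. Finally, $x_n$ is supported on $U$ because $h_n \in V$.
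\end{proof}

\begin{theorem}\label{thm.torsion-free}
Let $G$ be a countable group and $k \geq 1$. Assume that $G^k$ carries a mean that is invariant under diagonal conjugation and gives positive weight to the set of tuples that generate an infinite subgroup. Then $G$ has property Gamma.

In particular, a countable torsion free group has property Gamma if and only if it is inner amenable.
\end{theorem}
\begin{proof}
Let $I \subset G^k$ be the set of tuples that generate an infinite subgroup, and let $\Gamma = G$ act by conjugation. Restricting and normalizing the mean gives an invariant mean on $I$. The stabilizer of a tuple fixes every element of the subgroup that the tuple generates. Propositions \ref{prop.sequences} and \ref{prop.unitaries} therefore provide unitaries $w_n \in L(G)$ such that $w_n \to 0$ weakly and $\|u_g w_n - w_n u_g\|_2 \to 0$ for all $g \in G$. Since the $u_g$ span a $\|\cdot\|_2$-dense subspace, $L(G)$ has property Gamma.

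If $G$ is torsion free and inner amenable, this applies with $k = 1$ and $I = G \setminus \{e\}$. The converse is Effros' observation, recalled in the introduction.
\end{proof}

\section{Every counterexample has an infinite chain of finite centralizers}

By a \emph{centralizer} in $G$, we mean a subgroup of the form $C_G(K)$ with $K \subset G$. We consider the following condition.
\begin{equation}\label{eq.chain}
\text{$G$ has no infinite strictly increasing sequence of finite centralizers.}
\end{equation}

\begin{theorem}\label{thm.main}
A countable group $G$ satisfying \eqref{eq.chain} has property Gamma if and only if it is inner amenable. Condition \eqref{eq.chain} holds in each of the following cases.
\begin{enumerate}
\item $G$ has no infinite locally finite subgroup. This includes all virtually torsion free groups and all groups with a bound on the orders of their finite subgroups.
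\item $G$ is linear over an arbitrary field.
\end{enumerate}
\end{theorem}

For a finite tuple $x = (g_1,\ldots,g_k)$ in $G$, with $k \geq 0$, we write $B(x) = C_G(C_G(\{g_1,\ldots,g_k\}))$. This is the subgroup of all elements fixed by the stabilizer of $x$ under conjugation. Let $I_\infty$ be the countable set of all tuples $x$, of any length, for which $B(x)$ is infinite. The point of the next lemma is that we sample elements from an invariant mean until $B(x)$ becomes infinite. The number of samples need not be bounded.

\begin{lemma}\label{lem.stopping}
If $G$ is inner amenable and satisfies \eqref{eq.chain}, then $I_\infty$ carries a conjugation invariant mean.
\end{lemma}
\begin{proof}
Fix a conjugation invariant mean $m$ on $G$ that vanishes on finite sets, and denote conjugation by $g \cdot x$. When $B(x)$ is finite, we call the tuples $(x,s)$ with $s \in G \setminus B(x)$ the \emph{successors} of $x$. Tuples in $I_\infty$ have no successors. Since $B(x,s)$ contains both $B(x)$ and $s$, passing to a successor strictly increases $B(x)$. By \eqref{eq.chain}, there is no infinite sequence of tuples in which every term is followed by one of its successors. The successor relation is thus well founded.

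By well founded recursion, we define for every tuple $x$ a mean $m_x$ on $I_\infty$. If $x \in I_\infty$, we let $m_x$ be the point mass at $x$. Otherwise, we put
$$m_x(Z) = \int_{G \setminus B(x)} m_{(x,s)}(Z) \; dm(s) \quad\text{for all } Z \subset I_\infty \; .$$
This is a mean because $m(B(x)) = 0$.

We claim that $m_{g \cdot x}(g \cdot Z) = m_x(Z)$ for all $g \in G$ and $Z \subset I_\infty$. This is clear if $x \in I_\infty$. If $B(x)$ is finite and the claim holds for all successors of $x$, then the invariance of $m$ and the equality $B(g \cdot x) = g \cdot B(x)$ give
$$m_{g \cdot x}(g \cdot Z) = \int_{G \setminus B(x)} m_{(g \cdot x, \, g \cdot s)}(g \cdot Z) \; dm(s) = \int_{G \setminus B(x)} m_{(x,s)}(Z) \; dm(s) = m_x(Z) \; .$$
The claim follows by well founded induction. The mean associated with the empty tuple is therefore conjugation invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
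Assume that $G$ is inner amenable and satisfies \eqref{eq.chain}. By Lemma \ref{lem.stopping}, Proposition \ref{prop.sequences} applies to the conjugation action on $I = I_\infty$. Proposition \ref{prop.unitaries} then gives property Gamma, as in the proof of Theorem \ref{thm.torsion-free}. The converse holds for every group.

The union of an infinite strictly increasing sequence of finite subgroups is infinite and locally finite. This proves 1. If $G < \operatorname{GL}(d,\mathbb{K})$, every centralizer $C$ in $G$ is the intersection of $G$ with a linear subspace of $M_d(\mathbb{K})$, so that $C = G \cap \operatorname{span} C$. A strictly increasing sequence of centralizers thus has at most $d^2$ terms. This proves 2.
\end{proof}

The groups of \cite{Va09,Li26} show that \eqref{eq.chain} cannot be omitted. Its failure does not exclude property Gamma, as the group of finitely supported permutations of $\mathbb{N}$ illustrates. We do not characterize property Gamma among the groups that violate \eqref{eq.chain}.

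Recall that a pmp action $G \actson (X,\mu)$ is \emph{compact} if the image of $G$ in $\operatorname{Aut}(X,\mu)$ has compact closure.

\begin{corollary}\label{cor.consequences}
Let $G$ be a countable group satisfying \eqref{eq.chain}.
\begin{enumerate}
\item If $G$ is stable or McDuff, then $G$ has property Gamma.
\item If $G$ is inner amenable, then so is every countable group $G'$ with $L(G') \cong L(G)$.
\item If $G$ is inner amenable, then $L^\infty(X) \rtimes G$ has property Gamma for every compact pmp action $G \actson (X,\mu)$ on a standard probability space.
\end{enumerate}
\end{corollary}
\begin{proof}
Stable groups are McDuff, and McDuff groups are inner amenable by \cite[Proposition 4.1]{DV16}. So 1 follows from Theorem \ref{thm.main}. In 2, the algebra $L(G')$ has property Gamma, which implies that $G'$ is inner amenable.

To prove 3, denote the action by $\si$ and put $M = L^\infty(X) \rtimes G$. Let $\cS$ consist of all $\Ad u_g$, $g \in G$, and all $\Ad f$, where $f$ runs through a countable $\|\cdot\|_2$-dense set of unitaries in $L^\infty(X)$. Given $\eps > 0$ and finitely many such unitaries $f_1,\ldots,f_r$, the set
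$$U = \{g \in G \mid \|\si_g(f_l) - f_l\|_2 < \eps \;\text{ for } l = 1,\ldots,r\}$$
is a Bohr neighborhood, by compactness of the action. If $x = \sum_{g \in U} \lambda_g u_g$ with $\lambda_g \in \mathbb{C}$ and $\|x\|_2 = 1$, then
$$\|f_l x - x f_l\|_2^2 = \sum_{g \in U} |\lambda_g|^2 \, \|f_l - \si_g(f_l)\|_2^2 \leq \eps^2 \; .$$
Lemma \ref{lem.stopping} and Proposition \ref{prop.sequences} thus provide a $(\Sigma,\eps)$-sequence in $L(G) \subset M$ for every finite $\Sigma \subset \cS$. By Proposition \ref{prop.unitaries}, $M$ has property Gamma.
\end{proof}

Choda \cite{Ch81} proved that the crossed product by a free strongly ergodic action of a non inner amenable group does not have property Gamma. Point 3 is a converse for compact actions. For free ergodic compact actions of inner amenable groups, Kida and Tucker-Drob \cite{KT18} had shown that the orbit equivalence relation is inner amenable.

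The middle arrow of Figure \ref{fig.summary} cannot be reversed. Indeed, by \cite[Theorem 2.1]{DV16}, Kida's group $\langle H, t \mid t^{-1} a^p t = a^q \rangle$ has property Gamma and is not McDuff. Here $H$ is a property~(T) group, $a \in H$ is central of infinite order and $p,q$ are non zero integers with $|p| \neq |q|$. One can take $H$ torsion free, by passing to a congruence subgroup of the example in \cite{DV16}, and then the HNN extension is torsion free as well. We do not know whether every torsion free McDuff group is stable.

\section{Strongly ergodic affine actions on connected groups have spectral gap}

A pmp action $\Gamma \actson^\si (X,\mu)$ has \emph{spectral gap} if $L^2(X) \ominus \mathbb{C}1$ has no sequence of almost invariant unit vectors. It is \emph{strongly ergodic} if every bounded almost invariant sequence $F_n \in L^\infty(X)$ satisfies $\|F_n - \int F_n \, d\mu\|_2 \to 0$. Spectral gap implies strong ergodicity. Schmidt's counterexample to the converse \cite[Example 2.7]{Sc81} inspired the construction in \cite{Va09}. The two notions are known to agree for affine actions on tori \cite{BG11} and on finite dimensional solenoids \cite{BF18}. Our method removes the restriction on the dimension.

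\begin{theorem}\label{thm.affine}
Let $X$ be a compact connected metrizable abelian group with its Haar measure, and let a countable group $\Gamma$ act on $X$ by affine transformations. The following are equivalent.
\begin{enumerate}
\item The action is strongly ergodic.
\item The action has spectral gap.
\item The dual action of $\Gamma$ on $\widehat{X} \setminus \{e\}$ has no invariant mean.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $G = \widehat{X}$ and identify $L^\infty(X) = L(G)$. Since $X$ is connected, $G$ is torsion free. Every $\gamma \in \Gamma$ acts as $x \mapsto t_\gamma \, \varphi_\gamma(x)$, where $t_\gamma \in X$ and $\varphi_\gamma$ is a continuous automorphism of $X$. The dual action is given by $\gamma \cdot g = g \circ \varphi_\gamma^{-1}$. On $L(G)$, we have $\si_\gamma = \beta_\gamma \circ \al_\gamma$, where $\beta_\gamma(u_g) = \overline{g(t_\gamma)} \, u_g$.

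The implication $2 \Rightarrow 1$ is immediate. If 2 fails, the squared moduli of the Fourier coefficients of almost invariant unit vectors are almost invariant probability measures on $G \setminus \{e\}$. This proves $3 \Rightarrow 2$.

Finally, assume that 3 fails. The stabilizer of any $g \in G \setminus \{e\}$ fixes all powers of $g$, so that Proposition \ref{prop.sequences} applies to $I = G \setminus \{e\}$. Given a finite $\Sigma \subset \Gamma$ and $\eps > 0$, we use it with the Bohr neighborhood
$$U = \{g \in G \mid |g(t_\gamma) - 1| < \eps \;\text{ for all } \gamma \in \Sigma\} \; .$$
For $\gamma \in \Sigma$, the resulting sequence satisfies
$$\|\si_\gamma(x_n) - x_n\|_2 \leq \|\al_\gamma(x_n) - x_n\|_2 + \|\beta_\gamma(x_n) - x_n\|_2 \leq 2 \eps \; .$$
Proposition \ref{prop.unitaries}, with $\cS = \{\si_\gamma \mid \gamma \in \Gamma\}$, gives almost invariant unitaries in $L^\infty(X)$ whose integrals tend to $0$. So 1 fails.
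\end{proof}

Connectedness is essential. The group of \cite{Li26} is a semidirect product $V \rtimes \Gamma$, where $V$ is an elementary abelian $2$-group and $V \setminus \{0\}$ carries a $\Gamma$-invariant mean. Hence $\Gamma \actson \widehat{V}$ has no spectral gap. This action is strongly ergodic, because a bounded almost invariant sequence in $L(V)$ is a central sequence in the factor $L(V \rtimes \Gamma)$, which does not have property Gamma.

\end{document}
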